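\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ot}{\operatorname{ot}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\p}{\partial}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}

\begin{document}

\title{On plastikstufe in tight and overtwisted contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The main theorem of \cite{Hua17} states that a contact manifold containing a plastikstufe is overtwisted. We show that this is false in every odd dimension at least 7. In dimension 7 there is even a closed counterexample. We also give a short proof of the statement when the core is nonpositively curved and has orderable fundamental group. These results decide the statement for every core in dimensions 5 and 7.
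\end{abstract}

\maketitle

\section{Introduction}

Overtwisted contact structures are those governed by the $h$-principle of Y. Eliashberg \cite{Eli89} in dimension 3, and of M. Borman, Eliashberg and E. Murphy \cite{BEM15} in general. All other contact structures are called \emph{tight}. The definition of overtwistedness in \cite{BEM15} is hard to verify, so one looks for simpler objects whose presence implies it. One candidate is K. Niederkr\"uger's \emph{plastikstufe} \cite{Nie06}, the product of a 2-dimensional overtwisted disk with a closed manifold, called the \emph{core}. Building on work of Murphy, Niederkr\"uger, O. Plamenevskaya and A. Stipsicz \cite{MNPS13}, R. Casals, Murphy and F. Presas proved the following.

\begin{theorem}[\cite{CMP19}] \label{thm:small}
Suppose a contact manifold contains a plastikstufe which lies in a smooth ball, has a sphere as its core, and has trivial rotation. Then the manifold is overtwisted.
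\end{theorem}

The main theorem of Y. Huang's paper \cite[Theorem 1.2]{Hua17} asserts that all three hypotheses can be dropped:
\begin{equation} \label{PS}
\text{\emph{every contact manifold containing a plastikstufe is overtwisted.}} \tag{PS}
\end{equation}
This criterion continues to be quoted, see for instance \cite{dPN26}. R. Chiang and Niederkr\"uger-Eid \cite{CN25} found parts of its proof unclear, and reproved it for toric cores, extending work of J. Adachi \cite{Ada16}.

The aim of this work was a simple proof of (\ref{PS}) in full generality. We do not give one, because the statement is false.

\begin{theorem} \label{thm:tight}
\leavevmode
\begin{enumerate}
\item For every $k \geq 0$ there is a tight open contact manifold of dimension $2k+7$ which contains a plastikstufe with core $S^2 \times T^k$.
\item The closed manifold $S^1 \times S^2 \times S^4$ has a tight contact structure which contains a plastikstufe with core $S^2$.
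\end{enumerate}
\end{theorem}

The 2-spheres in these cores are homologically nontrivial. The plastikstufes therefore do not lie in balls, and Theorem \ref{thm:small} is not contradicted. Apart from standard facts, the proof uses only the $h$-principle of \cite{BEM15} and C. Viterbo's theorem on the Maslov class of Lagrangian tori \cite{Vit90}.

For a large class of cores, (\ref{PS}) does hold and has a short proof. Call a group \emph{orderable} if it has a right-invariant total order. This is equivalent to having a left-invariant one.

\begin{theorem} \label{thm:OT}
Let $S$ be a closed connected manifold of positive dimension which has a metric of nonpositive sectional curvature and an orderable fundamental group. Then every contact manifold containing a plastikstufe with core $S$ is overtwisted.
\end{theorem}

For tori, and hence in dimension 5, this is the result of \cite{CN25}. Our proof is a shortened form of theirs. The extension to other cores comes from combining it with an observation of F. T. Farrell \cite{Far76}. Together, the two theorems settle the low dimensions.

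\begin{cor} \label{cor:low}
The statement \textup{(\ref{PS})} holds in dimension 5. In dimension 7 it holds for a given connected core $S$ if and only if $S$ is neither $S^2$ nor $\RR P^2$.
\end{cor}

We do not determine all the cores for which (\ref{PS}) holds in higher dimensions. Nor do we address the result of \cite{Hua17} on bordered Legendrian open books in dimension 5.

Section \ref{sec:outline} describes the ideas and their sources, and Section \ref{sec:prelim} states the results we quote. Section \ref{sec:disk} contains one lemma in dimension 3. Theorem \ref{thm:OT} is proved in Section \ref{sec:OT}, and Theorem \ref{thm:tight}(1) in Section \ref{sec:tight}. The closed example and Corollary \ref{cor:low} are in Section \ref{sec:examples}.

\section{Outline of the main ideas} \label{sec:outline}

A plastikstufe with core $S$ has a neighborhood $V \times \DD^*_\epsilon S$, where $V$ is an overtwisted 3-ball and $\DD^*_\epsilon S$ is a thin cotangent disk bundle. The product of $V$ with a large symplectic ball is overtwisted \cite{CMP19}, while the product with a small one is tight \cite{HMP20}. We show that $\DD^*_\epsilon S$ can behave like either, depending on $S$.

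\textsc{Step 1.} If $S$ is as in Theorem \ref{thm:OT}, its universal cover contains arbitrarily large balls. We flatten $V$ and stack the sheets of such a ball at different heights, as in \cite{CN25}. This produces the product of $V$ with a large symplectic ball.

\textsc{Step 2.} The symplectization of an overtwisted manifold contains a null-homotopic Lagrangian torus $L$ whose Maslov indices are all divisible by a large number. Viterbo's theorem forbids such a torus in $\CC^n$. That overtwisted symplectizations contain Lagrangians which cannot exist in $\CC^n$ is an idea going back to M.-P. Muller \cite{Mul90} and Murphy \cite{Mur13}.

\textsc{Step 3.} Let $S=S^2$, and add a small multiple of the area form to the symplectic form of $T^*S^2$. A null-homotopic Lagrangian survives this deformation. The deformed $T^*S^2$ is the line bundle $\OO(-2)$, see G. Benedetti and A. Ritter \cite[Appendix A]{BR20}, and so is a symplectic reduction of $\CC^3$ by a circle in $SU(3)$. We lift $L$ through the reduction, a familiar device (compare \cite{BC01}). The lift lies in the symplectization of the product of $V$ with a \emph{small} ball, which embeds in Euclidean space. So $L$ cannot exist, and $V \times \DD^*_\epsilon S^2$ is tight.

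\textsc{Step 4.} Inside this tight manifold we find a closed hypersurface $\Sigma$ which contains a plastikstufe and is convex in the sense of E. Giroux \cite{Gir91}. Then $\Sigma \times S^1$ is closed and tight.

\section{Overtwistedness criteria and plastikstufe} \label{sec:prelim}

Contact structures are cooriented, and \emph{overtwisted} has the meaning of \cite{BEM15}. We write $\lambda=p\,dq$ for the canonical form on any cotangent bundle, and $\lambda_0=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$ on $\CC^k$.

\subsection{Overtwisted contact structures}
An overtwisted disk is compact and contractible, so it lifts to every covering space. Hence a contact manifold with a tight covering is tight. We quote two further results.

\begin{theorem}[{\cite[Theorem 1.1 and Corollary 1.4]{BEM15}}] \label{thm:BEM}
\leavevmode
\begin{enumerate}
\item An almost contact structure which is a contact structure near a closed set is homotopic, relative to that set, to a contact structure.
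\item An open ball with any contact structure has a contact embedding into any overtwisted manifold of the same dimension.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1 and Remark 1.2]{CMP19}}] \label{thm:CMP}
Let $\beta$ be an overtwisted contact form on $\RR^3$ and let $k \geq 1$. There is $R>0$ such that every contact manifold of dimension $2k+3$ into which $(\RR^3 \times B^{2k}(R),\ker(\beta+\lambda_0))$ embeds is overtwisted.
\end{theorem}

\subsection{Plastikstufe}
In cylindrical coordinates on $\RR^3$ put
\[
\alpha_{\ot}=a(r)\,dz+b(r)\,d\theta, \qquad a(r)=\cos r, \quad b(r)=r\sin r,
\]
and $D_{\ot}=\{z=0,\ r \leq \pi\}$. For a closed manifold $S$, the model plastikstufe with core $S$ is
\[
P_S=D_{\ot} \times S \subset \big(\RR^3 \times T^*S,\ \ker(\alpha_{\ot}+\lambda)\big).
\]
The form $\alpha_{\ot}-\lambda$ used in \cite{Hua17} differs from ours by the map $p \mapsto -p$. A contact manifold \emph{contains} this plastikstufe if a neighborhood of $P_S$ embeds into it as an open contact submanifold.

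\subsection{Symplectizations and Maslov indices}
The symplectization of $(M,\ker\alpha)$ is $(\RR \times M,d(e^s\alpha))$. That of the standard $S^{2n-1}$ is $\CC^n \setminus \{0\}$. Contact embeddings lift to symplectic embeddings of symplectizations. On replacing the fiber coordinate $p$ by $e^sp$, the symplectization of $(M \times T^*S,\alpha+\lambda)$ becomes
\begin{equation} \label{eq:sympl}
\big(\RR \times M \times T^*S,\ d(e^s\alpha+\lambda)\big).
\end{equation}

A disk with boundary on a Lagrangian submanifold has a Maslov index. If the ambient manifold is contractible, the index depends only on the boundary loop and can be computed in any global symplectic frame.

\begin{theorem}[\cite{Vit90}] \label{thm:Viterbo}
Every embedded Lagrangian torus in $\CC^n$ contains a loop whose Maslov index lies in $[2,n+1]$.
\end{theorem}

\section{Flattening the overtwisted disk in dimension 3} \label{sec:disk}

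Put $\Delta=ab'-a'b=r+\sin r\cos r$ and $g=-ab/\Delta$. The vector field
\[
X_0=-z\,\p_z+g(r)\,\p_r
\]
is smooth on $\RR^3$. It is taken from \cite{CN25}, where it is attributed to discussions with P. Massot. Differentiation gives $\mathcal{L}_{X_0}\alpha_{\ot}=-(ab'/\Delta)\,\alpha_{\ot}$. So its flow $\psi_t(r,\theta,z)=(r_t,\theta,e^{-t}z)$ satisfies $\psi_t^*\alpha_{\ot}=f_t\,\alpha_{\ot}$ for a positive function $f_t$. Comparing coefficients, we get
\begin{equation} \label{eq:factor}
f_t\,a(r)=e^{-t}a(r_t), \qquad f_t\,b(r)=b(r_t).
\end{equation}

\begin{lemma} \label{lem:flatten}
Let $\pi<r_0 \leq 4$ and $t \geq 0$. Then $\psi_t$ maps $\{r<r_0\}$ into itself, and $f_t \leq 8$ on this set.
\end{lemma}

\begin{proof}
The first claim holds because $g(r_0)<0$. On $[0,4]$ we have $\frac14 \leq a^2+b^2 \leq 16$. By (\ref{eq:factor}),
\[
f_t^2\big(a(r)^2+b(r)^2\big) \leq a(r_t)^2+b(r_t)^2,
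\]
so $f_t^2 \leq 64$.
\end{proof}

\section{Plastikstufe implies overtwistedness for some aspherical cores} \label{sec:OT}

This section proves Theorem \ref{thm:OT}. Let $k=\dim S$ and $0<\epsilon<1/2$. Write
\[
V(h)=\{r<\pi+\epsilon,\ |z|<h\} \subset \RR^3, \qquad W(c,d)=\{|q|<c,\ |p|<d\} \subset T^*\RR^k.
\]
It suffices to show that $V(\epsilon) \times \DD^*_\epsilon S$ is overtwisted. Let $R$ be given by Theorem \ref{thm:CMP} for the form $\alpha_{\ot}$ on $V(1) \cong \RR^3$. We embed $V(1) \times B^{2k}(R)$ into $V(\epsilon) \times \DD^*_\epsilon S$ in three steps.

\medskip
\noindent\textsc{Step 1.} \textit{Changing the primitive.}
Identify $\CC^k$ with $T^*\RR^k$ so that $\lambda_0=\lambda-\frac12 d(p \cdot q)$. The Reeb field $(b'\p_z-a'\p_\theta)/\Delta$ of $\alpha_{\ot}$ has a complete flow $\phi_t$ which preserves $r$. The map
\[
(y,q,p) \mapsto (\phi_{-p \cdot q/2}(y),q,p)
\]
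pulls $\alpha_{\ot}+\lambda$ back to $\alpha_{\ot}+\lambda_0$. It embeds $V(1) \times B^{2k}(R)$ into $V(h) \times W(R,R)$ for some $h$.

\medskip
\noindent\textsc{Step 2.} \textit{Flattening.}
Put $c=16R/\epsilon$. The map
\[
(y,q,p) \mapsto (\psi_t(y),\,cq,\,f_t(y)\,p/c)
\]
multiplies $\alpha_{\ot}+\lambda$ by $f_t$. By Lemma \ref{lem:flatten}, it embeds $V(h) \times W(R,R)$ into $V(\eta) \times W(cR,\epsilon/2)$, where $\eta=e^{-t}h$. We can make $\eta$ as small as we like without changing $c$.

\medskip
\noindent\textsc{Step 3.} \textit{Stacking the sheets.}
By the Cartan--Hadamard and Rauch theorems, an exponential map $\exp:\RR^k \to S$ is the universal covering and satisfies $|d\exp(v)| \geq |v|$. Let $\Gamma$ be the deck group, with a right-invariant order. As $\Gamma$ is countable, there is a strictly increasing map $\nu:\Gamma \to \RR$. Choose a compactly supported smooth function $\chi \geq 0$ with $\sum_{\gamma}\chi(\gamma^{-1}q)=1$ for all $q$, and put
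\[
F(q)=\sum_{\gamma \in \Gamma}\nu(\gamma)\,\chi(\gamma^{-1}q).
\]
If $\gamma_0>1$, then $F(\gamma_0q)=\sum_\gamma\nu(\gamma_0\gamma)\chi(\gamma^{-1}q)>F(q)$. So $F$ is injective on each fiber of $\exp$ (compare \cite{Far76}).

Let $B \subset \RR^k$ be the closed ball of radius $cR$. By compactness there is $d>0$ such that $|F(q)-F(q')| \geq d$ for all distinct $q,q' \in B$ with $\exp q=\exp q'$. Choose $\tau>0$ with $\tau|F|<\epsilon/2$ and $\tau|dF|<\epsilon/2$ on $B$. Then choose $\eta<\frac12\min(\epsilon,\tau d)$. The map
\[
(r,\theta,z,q,p) \mapsto \Big(r,\ \theta,\ z+\tau F(q),\ \exp q,\ (p-\tau a(r)\,dF_q) \circ (d\exp_q)^{-1}\Big)
\]
is a local diffeomorphism which pulls $\alpha_{\ot}+\lambda$ back to $\alpha_{\ot}+\lambda$. It sends $V(\eta) \times W(cR,\epsilon/2)$ into $V(\epsilon) \times \DD^*_\epsilon S$. If two points of this domain have the same image and $q \neq q'$, then $\tau d \leq |z-z'|<2\eta$, which is impossible. If $q=q'$, the points are equal. So the map is an embedding, and Theorem \ref{thm:OT} follows. \qed

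\section{Plastikstufe does not imply overtwistedness in higher dimensions} \label{sec:tight}

From now on $V=\{r<5,\ |z|<2\} \subset \RR^3$. The following theorem implies Theorem \ref{thm:tight}(1), since the manifold in it is a neighborhood of $P_{S^2 \times T^k}$.

\begin{theorem} \label{thm:nbhd}
There is $\epsilon>0$ such that $V \times T^*T^k \times \DD^*_\epsilon S^2$, with the contact form $\alpha_{\ot}+\lambda$, is tight for all $k \geq 0$.
\end{theorem}

\subsection{A Lagrangian torus}

\begin{lemma} \label{lem:torus}
The symplectization of an overtwisted manifold of dimension $2n-1 \geq 5$ contains a contractible open set $\OO$ and an embedded Lagrangian torus $L \subset \OO$ whose Maslov indices in $\OO$ are all multiples of $4n-2$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:BEM}(2), it suffices to find such a torus in the symplectization of an open ball with some contact structure.

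Let $L=\{|z_1|=\dots=|z_n|\} \subset S^{2n-1}$ be the Clifford torus. Let $(D,\xi)$ be the complement, in the standard contact sphere, of a point not on $L$. Then $L$ is Lagrangian in the symplectization $\RR \times D \subset \CC^n$. A loop $\gamma$ in $L$ has Maslov index $2\deg(\varphi|_\gamma)$, where $\varphi=\arg(z_1 \cdots z_n)$.

A symplectic frame of $\xi$, together with the Reeb field, identifies $TD$ with the trivial bundle with fiber $\CC^{n-1} \oplus \RR$. The loop
\[
G_0(\vartheta)=\diag(e^{2ni\vartheta},1,\dots,1) \in U(n-1)
\]
is contractible in $SO(2n-1)$, because $\pi_1SO(2n-1)=\ZZ/2$ and $2n$ is even. So there is a smooth map $G:D \to SO(2n-1)$ equal to $G_0 \circ \varphi$ near $L$. View $G$ as an automorphism of $TD$, and use it to push forward $\xi$, its symplectic form and its frame. We obtain a framed almost contact structure. Near $L$ the structure is unchanged, since $G$ is unitary there, but the frame is multiplied by $G_0 \circ \varphi$.

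By Theorem \ref{thm:BEM}(1), this structure is homotopic, relative to a neighborhood of $L$, to a contact structure $\xi'$. Carry the frame along the homotopy, keeping it fixed near $L$. The torus $L$ is Lagrangian in the symplectization of $(D,\xi')$. The tangent bundle of this symplectization is $\xi' \oplus \CC$, so Maslov indices can be computed in the new frame. The change of frame subtracts $2\deg\det(G_0 \circ \varphi|_\gamma)$. Hence $\gamma$ now has Maslov index $(2-4n)\deg(\varphi|_\gamma)$.
\end{proof}

\subsection{The twisted cotangent bundle of $S^2$}
Write $T^*S^2=\{(q,p) \in \RR^3 \times \RR^3 : |q|=1,\ q \cdot p=0\}$, and let $\sigma$ be the pullback to $T^*S^2$ of the area form. For $\zeta=(x,w) \in \CC^2 \times \CC$ put
\begin{equation} \label{eq:action}
e^{i\vartheta} \cdot (x,w)=(e^{i\vartheta}x,\ e^{-2i\vartheta}w).
\end{equation}
For $\delta>0$, this circle action is free on the hypersurface
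\[
C_\delta=\{|x|^2-2|w|^2=4\delta\} \subset \CC^3,
\]
and its orbits are the characteristics of $C_\delta$. The identification of the quotient is known (see \cite[Appendix A]{BR20}). We give a direct proof, since we need an estimate as well.

\begin{lemma} \label{lem:reduction}
For each $\delta>0$ there is a principal circle bundle $\Pi:C_\delta \to T^*S^2$ for the action \textup{(\ref{eq:action})} such that
\[
\Pi^*(d\lambda+\delta\sigma)=d\lambda_0|_{C_\delta}, \qquad |\zeta|^2 \leq 6(|p|+\delta) \ \text{ whenever } \Pi(\zeta)=(q,p).
\]
\end{lemma}

\begin{proof}
Identify $\CC^2$ with the quaternions $\HH$, with $i$ acting as left multiplication by $\bi$. Identify $\RR^3$ with the imaginary quaternions. For $x \neq 0$ put $m=|x|^2/4$, and consider the positive orthonormal frame
\[
(e_1,e_2,e_3)=|x|^{-2}(\bar x\,\bi\,x,\ \bar x\,\bj\,x,\ \bar x\,\bk\,x).
\]
On the unit sphere, $\kappa=dx\,\bar x$ is imaginary and its $\bi$-component is $2\lambda_0$. There we also have $de_3=\bar x(\bk\kappa-\kappa\bk)x$, so $e_2 \cdot de_3=4\lambda_0$. By homogeneity,
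\begin{equation} \label{eq:hopf}
\lambda_0=m\,e_2 \cdot de_3 \quad \text{on } \HH \setminus \{0\}.
\end{equation}

On $C_\delta$ we have $m=\delta+|w|^2/2$. Define $\Pi(x,w)=(q,p)$ by
\[
p=\sqrt{\tfrac{m+\delta}{2}}\ |x|^{-2}\,\bar x\,\bar w\,\bj\,x, \qquad q=\frac{\delta e_1+e_1 \times p}{m}.
\]
This map is smooth and invariant under (\ref{eq:action}). We have $p \perp e_1$ and $|p|^2=m^2-\delta^2$. Hence $|q|=1$ and $q \perp p$. Moreover $|\zeta|^2=6m-2\delta \leq 6(|p|+\delta)$.

Since $x \mapsto e_1$ is the Hopf map, $(e_1,p)$ identifies $C_\delta/S^1$ with the manifold of orthogonal pairs in $S^2 \times \RR^3$. The map $(e_1,p) \mapsto (q,p)$ has the smooth inverse
\[
e_1=\frac{\delta q-q \times p}{\sqrt{|p|^2+\delta^2}}.
\]
So $\Pi$ is a principal bundle.

It is enough to compare the 2-forms on the dense set where $w=|w|e^{i\varphi} \neq 0$. There put
\[
u=p/|p|=\cos\varphi\,e_2-\sin\varphi\,e_3, \qquad v=e_1 \times u, \qquad \nu=q \times u.
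\]
Then $u \cdot dv=e_2 \cdot de_3+d\varphi$, so (\ref{eq:hopf}) gives
\[
\lambda_0|_{C_\delta}=m\,e_2 \cdot de_3+(m-\delta)\,d\varphi=m\,u \cdot dv-\delta\,d\varphi.
\]
From $mq=\delta e_1+|p|v$ and $m\nu=\delta v-|p|e_1$ we get $mv=|p|q+\delta\nu$. As $u$ is orthogonal to $v$, $q$ and $\nu$, it follows that
\[
m\,u \cdot dv=p \cdot dq+\delta\,u \cdot d\nu.
\]
Finally, expanding in the positive orthonormal frame $(q,u,\nu)$ gives
\[
d(u \cdot d\nu)=(q \cdot du) \wedge (q \cdot d\nu)=(u \cdot dq) \wedge (\nu \cdot dq)=\sigma. \qedhere
\]
\end{proof}

\subsection{An embedding into Euclidean space}
Let $E=\RR \times V \times T^*T^k$ be the symplectization of $V \times T^*T^k$, written as in (\ref{eq:sympl}).

\begin{lemma} \label{lem:embed}
There is $\rho>0$, independent of $k$, such that
\[
\UU=\{|\zeta|^2<\rho e^s\} \subset E \times \CC^3
\]
embeds symplectically into $\CC^{k+5}$.
\end{lemma}

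\begin{proof}
The graph of the 1-form $\alpha_{\ot}$ is an embedding
\[
\RR^3 \to \{0\} \times T^*\RR^3 \subset \RR \times T^*\RR^3
\]
which pulls $dt+\lambda$ back to $\alpha_{\ot}$. It is thus a contact embedding into the standard $\RR^7 \subset S^7$. Its symplectic normal bundle is trivial, because $\RR^3$ is contractible. Since $\overline V$ is compact, the contact neighborhood theorem \cite[Section 2.5]{Gei08} gives $\rho>0$ and a contact embedding
\[
\big(V \times \{x \in \CC^2 : |x|^2<\rho\},\ \ker(\alpha_{\ot}+\lambda_0)\big) \to S^7.
\]
Pass to symplectizations and replace $x$ by $e^{s/2}x$. We obtain a symplectic embedding into $\CC^4$ of the subset $\{|x|^2<\rho e^s\}$ of $(\RR \times V \times \CC^2,d(e^s\alpha_{\ot}+\lambda_0))$.

The set $\UU$ lies in the product of this subset with $\CC \times T^*T^k=T^*(\RR \times T^k)$. The second factor embeds into $T^*\RR^{k+1}=\CC^{k+1}$, because $\RR \times T^k$ is diffeomorphic to an open subset of $\RR^{k+1}$.
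\end{proof}

\subsection{Proof of Theorem \ref{thm:nbhd}}
Put $\epsilon=\rho/7$ and $n=k+4$. Suppose that $V \times T^*T^k \times \DD^*_\epsilon S^2$, which has dimension $2n-1$, is overtwisted. Its symplectization is the open set
\[
\{|p|<\epsilon e^s\} \subset (E \times T^*S^2,\omega),
\]
where $\omega$ is the product form and $p$ is the fiber coordinate of $T^*S^2$. Let $L \subset \OO$ be given by Lemma \ref{lem:torus} in this open set.

\medskip
\noindent\textsc{Step 1.} \textit{Twisting.}
The forms $\omega_t=\omega+t\sigma$ are symplectic. Since $\OO$ is contractible, $\sigma=d\beta$ on $\OO$. Define vector fields $Y_t$ on $\OO$ by $\iota_{Y_t}\omega_t=-\beta$. Their flow exists near the compact set $L$ for small times, and it pulls $\omega_t$ back to $\omega$. It carries $L$ to tori $L_t \subset \OO$ which are Lagrangian for $\omega_t$. By continuity, $L_t$ has the same Maslov indices as $L$. Fix $\delta>0$ so small that $L_\delta$ is defined and $6\delta<\epsilon e^s$ on $L_\delta$.

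\medskip
\noindent\textsc{Step 2.} \textit{Lifting.}
Let $\widehat L \subset E \times C_\delta$ be the preimage of $L_\delta$ under $\mathrm{id} \times \Pi$. By Lemma \ref{lem:reduction}, it is an embedded Lagrangian submanifold of $E \times \CC^3$. The circle bundle $\mathrm{id} \times \Pi$ has a section over the contractible set $\OO$, so $\widehat L \cong L_\delta \times S^1$ is a torus. On $\widehat L$ we have
\[
|\zeta|^2 \leq 6|p|+6\delta<7\epsilon e^s=\rho e^s.
\]
Thus $\widehat L \subset \UU$, and Lemma \ref{lem:embed} makes $\widehat L$ a Lagrangian torus in $\CC^{n+1}$.

\medskip
\noindent\textsc{Step 3.} \textit{Maslov indices.}
The group $\pi_1(\widehat L)$ is generated by an orbit of (\ref{eq:action}) and by the loops lying in the section.

An orbit bounds a disk in $\{\mathrm{pt}\} \times \CC^3$. Along the orbit, the tangent planes of $\widehat L$ are obtained from a single plane by applying $\mathrm{id} \oplus \diag(e^{i\vartheta},e^{i\vartheta},e^{-2i\vartheta})$. These matrices have determinant 1, so the disk has Maslov index 0.

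A loop in the section bounds the lift of a disk in $\OO$. Along $E \times C_\delta$, the generator of the action spans a trivial complex line bundle. Its symplectic complement is the pullback of $(T(E \times T^*S^2),\omega_\delta)$. In this splitting, $T\widehat L$ is the sum of the real line spanned by the generator and the pullback of $TL_\delta$. So the lifted disk has the same Maslov index as the disk in $\OO$, which is a multiple of $4n-2$.

The inclusion $\UU \subset E \times \CC^3$ is a homotopy equivalence, so all these disks can be homotoped into $\UU$ relative to their boundaries. Therefore every Maslov index of $\widehat L$ in $\CC^{n+1}$ is a multiple of $4n-2$. But Theorem \ref{thm:Viterbo} provides an index in $[2,n+2]$, and $n+2<4n-2$. This contradiction proves the theorem. \qed

\begin{remark}
In \cite[Section 7]{Hua17}, a loose Legendrian sphere is built in an arbitrary neighborhood of a plastikstufe, and is claimed to be isotopic to the standard unknot. The isotopy is omitted there, with a reference to the 5-dimensional case. That case uses a family of pairwise disjoint Legendrian loops, whereas the loops used in higher dimensions intersect one another. A loose standard unknot implies overtwistedness \cite[Theorem 1.1]{CMP19}. So by Theorem \ref{thm:nbhd}, no Legendrian sphere in a thin neighborhood of $P_{S^2}$ is both loose and a standard unknot.
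\end{remark}

\section{Examples} \label{sec:examples}

\subsection{A closed tight manifold containing a plastikstufe}
Let $N=V \times \DD^*_\epsilon S^2$ be the tight manifold of Theorem \ref{thm:nbhd} for $k=0$. Translation in $z$ preserves the contact form, so
\[
P'=\{r \leq \pi,\ z=1\} \times S^2 \subset N
\]
is a plastikstufe.

\begin{lemma} \label{lem:convex}
There are a compact domain in $N$, with smooth boundary $\Sigma \cong S^2 \times S^4$ containing $P'$, and a contact vector field $X$ on $N$ which points strictly into this domain along $\Sigma$.
\end{lemma}

\begin{proof}
A lift of the field $X_0$ of Section \ref{sec:disk} points into a suitable disk bundle, except along $r=\pi/2$. There we perturb both the boundary and the field, using two Hamiltonians with nowhere vanishing bracket. A similar pair underlies F. Bourgeois' construction \cite{Bou02}.

Work in the symplectization of $\RR^3 \times T^*S^2$, and put
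\[
U=e^sa(r), \qquad I=e^sb(r), \qquad P=e^sp, \qquad \varrho=\sqrt{U^2+I^2}.
\]
The Liouville form is $U\,dz+I\,d\theta+P \cdot dq$. For a function $H$, let $X_H$ be its Hamiltonian field, with the sign convention $X_I=\p_\theta$. If $H$ is homogeneous of degree one in $e^s$, then $X_H$ descends to a contact vector field.

\medskip
\noindent\textsc{Step 1.} \textit{Three Hamiltonians.}
Where $P \neq 0$, put $K=|P|$, $A_0=Kq_3$ and $B_0=P_3$. The field $X_K$ generates the unit speed geodesic flow, so $X_KA_0=B_0$ and $X_KB_0=-A_0$. Hence $X_{B_0}K=A_0$. Also $X_{B_0}q_3=1-q_3^2$, and therefore $X_{B_0}A_0=K$.

Fix an integer $\ell \geq 2$ with $4/(\ell-1)<\epsilon$. Where $r>0$, define
\[
A+iB=e^{-i\ell\theta}(A_0+iB_0).
\]
Then $\ell X_K-\p_\theta$ annihilates $A$ and $B$. Rotating the pair $(A_0,B_0)$ through an angle depending on $\theta$ does not change its bracket. Thus
\begin{equation} \label{eq:brackets}
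X_B(\ell K-I)=0, \qquad X_BA=K, \qquad |A| \leq K.
\end{equation}

\medskip
\noindent\textsc{Step 2.} \textit{The domain.}
Let $\chi(r) \in [0,1]$ be a cutoff function, supported in $(0,\pi)$ and equal to 1 near $\pi/2$. For $0<\tau<1$ put
\[
\Phi=\frac{\ell K+\tau\chi A}{\varrho}.
\]
This is a function on $\RR^3 \times T^*S^2$. It is smooth and positive where $p \neq 0$, and it is homogeneous of degree one in $p$. Let
\[
\Omega=\{r \leq 4,\ |z| \leq 1,\ \Phi \leq 1\}.
\]
On $\Omega$ we have $(\ell-1)K \leq \varrho$, so $|p| \leq 4/(\ell-1)$ and $\Omega \subset N$. Up to corners, $\Omega$ is $D^3 \times \DD^*S^2 \cong D^5 \times S^2$. Let $F$ be its face $\{\Phi=1\}$, and let $F_0=F \cap \{r=\pi/2\}$.

\medskip
\noindent\textsc{Step 3.} \textit{The vector field.}
We also write $X_0$ for the generator of the contact flow
\[
(y,q,p) \mapsto (\psi_t(y),\,q,\,f_t(y)\,p).
\]
It points strictly inward along the faces $r=4$ and $z=\pm1$. By (\ref{eq:factor}), its lift to the symplectization fixes $\theta$, $q$, $P$ and $I$, and satisfies $X_0U=U$. On $F$ this gives
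\[
X_0\Phi=-\frac{a^2}{a^2+b^2}+\tau\,g\,\chi'\,\frac{A}{\varrho}, \qquad \frac{|A|}{\varrho} \leq 1.
\]
The only zero of $a$ in $[0,4]$ is $\pi/2$, and $\chi'$ vanishes near it. So we can fix $\tau$ so small that $X_0\Phi<0$ on $F \setminus F_0$, while $X_0\Phi=0$ on $F_0$.

Let $X_1$ be a contact vector field whose Hamiltonian equals $-B$ near $F_0$. At points over $F_0$ we have $U=0$, so $\varrho=I$ and $d\varrho=dI$. By (\ref{eq:brackets}), at these points
\[
X_1\Phi=\frac{X_1(\ell K-I+\tau A)}{\varrho}=-\frac{\tau K}{\varrho}<0.
\]
By compactness, for small $c>0$ the contact vector field $X=X_0+cX_1$ points strictly inward along every face of $\Omega$. We may therefore round the corners while keeping the boundary transverse to $X$. This leaves $P'$ in the boundary, since $P'$ lies in the interior of the face $z=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tight}(2)]
For small $\eta>0$, the flow of $X$ embeds $\Sigma \times (-\eta,\infty)$ into $N$. The induced contact structure is invariant under translation in the second factor. It therefore extends to $\Sigma \times \RR$ and descends to
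\[
Y=\Sigma \times \RR/\ZZ \cong S^1 \times S^2 \times S^4.
\]
A neighborhood of $\Sigma \times \{0\}$ in $Y$ is contactomorphic to a neighborhood of $\Sigma$ in $N$, so $Y$ contains the plastikstufe $P'$. Every compact subset of $\Sigma \times \RR$ can be translated into $\Sigma \times (0,\infty) \subset N$. Hence $\Sigma \times \RR$ is tight, and so is its quotient $Y$.
\end{proof}

\subsection{Cores of dimension one and two}

\begin{proof}[Proof of Corollary \ref{cor:low}]
In dimension 5, each component of the core is a circle, and Theorem \ref{thm:OT} applies.

A closed connected surface other than $S^2$ and $\RR P^2$ has a flat or a hyperbolic metric, and its fundamental group is orderable \cite[Theorem 1.4]{BRW05}. So Theorem \ref{thm:OT} applies again.

For $S^2$, the manifold $N$ is a counterexample to (\ref{PS}). For $\RR P^2$, the manifold $V \times \DD^*_\epsilon\RR P^2$ is covered by $N$, so it is a counterexample as well.
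\end{proof}

\end{document}
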